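\documentclass[11pt, oneside]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\id}{\operatorname{id}}

\theoremstyle{plain}
\newtheorem{question}{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[A dimension-free form of Shikata's theorem]{Normal invariants of bi-Lipschitz homeomorphisms and a dimension-free form of Shikata's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
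\begin{abstract}
We show that a homeomorphism between closed Riemannian manifolds has trivial smooth normal invariant whenever its bi-Lipschitz distortion is less than $\sqrt2$, whatever the dimension. For simply connected manifolds of even dimension at least six, such a homeomorphism is therefore homotopic to a diffeomorphism, so the constant in Shikata's diffeomorphism theorem can be chosen independently of the dimension. In odd dimensions the same holds up to connected sum with a homotopy sphere that bounds a parallelizable manifold. For arbitrary fundamental groups, such a homeomorphism preserves the stable tangent bundle and, in dimensions at least five, the existence of a metric of positive scalar curvature.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}\label{sec:introduction}

Several criteria are known under which a map or an atlas of only Lipschitz regularity determines a smooth structure (see, for example, \cite{Shikata66}, \cite{Karcher72}, \cite{Sullivan95}, \cite{HeinonenKeith11}, \cite{KondoTanaka17}). Some hypothesis is needed. Every exotic sphere of dimension at least five is bi-Lipschitz homeomorphic to the standard sphere, and these include Hitchin's spheres \cite{Hitchin74}, which carry no metric of positive scalar curvature. The rational Pontryagin classes are topological invariants by Novikov's theorem \cite{Novikov65}, but Milnor \cite{Milnor64} showed that even a piecewise linear homeomorphism need not preserve the stable tangent bundle or the integral Pontryagin classes.

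The simplest hypothesis is a bound on the distortion. Let $f: M\to N$ be a homeomorphism between Riemannian manifolds. For $x\in M$, let $K(f,x)$ be the infimum of the ratios $L/\ell$, taken over all $0<\ell\leq L$ such that
\begin{equation}\label{eq:distortion}
\ell\, d(y,z)\leq d(f(y),f(z))\leq L\, d(y,z)
\end{equation}
for all $y,z$ in some neighborhood of $x$. We call $K(f):=\sup_x K(f,x)$ the \emph{distortion} of $f$. Thus $K(f^{-1})=K(f)$, and a $\lambda$-bi-Lipschitz homeomorphism has $K(f)\leq\lambda^2$. Shikata \cite{Shikata66} proved that nearly isometric manifolds are diffeomorphic, and Karcher \cite{Karcher72} sharpened the constant, which we quote from \cite{KondoTanaka17}:

\begin{theorem}[cf. \cite{Shikata66}, \cite{Karcher72}]\label{thm:shikata}
Let $M$ and $N$ be closed Riemannian $n$-manifolds. If there is a $\lambda$-bi-Lipschitz homeomorphism from $M$ to $N$ with
\begin{equation}\label{eq:karcher}
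\lambda^2<1+\Big(\tfrac{8}{\pi}(n-1)\Big)^{-1/2},
\end{equation}
then $M$ and $N$ are diffeomorphic.
\end{theorem}

The right-hand side of (\ref{eq:karcher}) tends to $1$ as $n\to\infty$, and one would like to know whether it has to. Shikata \cite{Shikata67} used his theorem to prove a differentiable sphere theorem with a pinching constant depending on $n$. That dependence was later removed by other methods (see \cite{SugimotoShiohama71}, \cite{Ruh71}, \cite{BrendleSchoen09}), which use the curvature hypothesis. For maps, Kondo -- Tanaka \cite{KondoTanaka17} obtained criteria that do not involve $n$, but these require nonsingularity in the sense of Clarke, or bounds on angles or second derivatives. When only the distortion is controlled, (\ref{eq:karcher}) is the best published bound that we are aware of, and it is the bound used in \cite{KondoTanaka17} and \cite{KondoTanaka20}.

Theorem \ref{thm:shikata} is proved by mollifying the map, using that a map of small distortion is close to a linear isometry on each small ball (cf. \cite{John61}). This closeness is not uniform in $n$. By work of Matou\v{s}kov\'a \cite{Matouskova02} and Kalton \cite{Kalton03}, a $(1+\varepsilon)$-bi-Lipschitz map of the unit ball of $\R^n$ can be at distance comparable to $\varepsilon\log n$ from every isometry. Nevertheless, we prove the following.

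\begin{theorem}\label{thm:main}
Let $M$ and $N$ be closed connected Riemannian manifolds of dimension $n\geq5$, and let $f:M\to N$ be a homeomorphism with $K(f)<\sqrt2$.
\begin{enumerate}
\item\label{item:even} If $n$ is even and $\pi_1(M)$ is trivial, or finite of odd order, then $f$ is homotopic to a diffeomorphism.
\item\label{item:odd} If $n$ is odd and $\pi_1(M)$ is trivial, then $N$ is diffeomorphic to $M\#\Sigma$, where $\Sigma$ is a homotopy sphere that bounds a parallelizable manifold.
\item\label{item:product} For every $n\geq5$ and every fundamental group, $M\times S^2$ is diffeomorphic to $N\times S^2$.
\item\label{item:psc} For every $n\geq5$ and every fundamental group, $M$ admits a metric of positive scalar curvature if and only if $N$ does.
\end{enumerate}
\end{theorem}

The constant $\sqrt2$ exceeds the right-hand side of (\ref{eq:karcher}) for all $n\geq4$. The theorem shows in particular that, for any choice of metrics, every homeomorphism from an even-dimensional exotic sphere of dimension at least six to the standard sphere has distortion at least $\sqrt2$. The same holds for Hitchin's spheres in all dimensions. If $n\equiv1\bmod4$, then there are at most two possibilities for $\Sigma$ in (\ref{item:odd}), the standard sphere and the Kervaire sphere \cite{KervaireMilnor63}.

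\begin{corollary}\label{cor:diffeotopy}
Let $n\geq6$ be even, and let $\phi$ be a diffeomorphism of the round sphere $S^{n-1}$ such that $\sup|d\phi|\cdot\sup|d\phi^{-1}|<\sqrt2$. Then $\phi$ is smoothly isotopic to an isometry.
\end{corollary}

\begin{proof}[Proof of Corollary \ref{cor:diffeotopy}]
We may assume that $\phi$ preserves orientation. Put $L=\sup|d\phi|$ and $\ell=(\sup|d\phi^{-1}|)^{-1}$. Since $\phi$ preserves the total volume, $\ell\leq1\leq L$. Form the twisted sphere $\Sigma_\phi$ from two copies of $\R^n$ by identifying $ru$ in the second copy with $r^{-1}\phi(u)$ in the first, for $r>0$ and $u\in S^{n-1}$. The identity of the first copy extends to a homeomorphism $f:\Sigma_\phi\to\Sigma_{\id}=S^n$, which is given in the second copy by $ru\mapsto r\phi(u)$.

Let $g$ be a metric on $S^n$ that equals the Euclidean metric $\delta$ on the unit ball of the second copy. Equip $\Sigma_\phi$ with the smooth metric $\chi\delta+(1-\chi)f^*g$, where $0\leq\chi\leq1$ is supported in the unit ball of the second copy and equals $1$ near the origin. Then $K(f)\leq L/\ell<\sqrt2$, so $\Sigma_\phi$ is diffeomorphic to $S^n$ by Theorem \ref{thm:main}. By Cerf's theorem \cite{Cerf70}, $\phi$ is isotopic to the identity.
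\end{proof}

Theorem \ref{thm:main} is deduced by surgery from the following statement, which holds in all dimensions and for all fundamental groups. A version for families of maps is given in the next section (see Theorem \ref{thm:bundles}).

\begin{theorem}\label{thm:normalinvariant}
Let $f:M\to N$ be a homeomorphism between closed Riemannian manifolds with $K(f)<\sqrt2$. Then the smooth normal invariant $\nu(f)\in[N,G/O]$ is trivial. In particular, $TM$ and $f^*TN$ are stably isomorphic vector bundles, and $f$ preserves the integral Pontryagin classes.
\end{theorem}

These results do not give a dimension-free version of Theorem \ref{thm:shikata} for all manifolds. Theorem \ref{thm:normalinvariant} determines $M$ only up to the action of the surgery obstruction group on the structure set of $N$, and our argument gives no information about that action. The first case left open is the following.

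\begin{question}
Is there $K>1$ such that, for every odd $n$, a homotopy $n$-sphere that bounds a parallelizable manifold and admits a homeomorphism to $S^n$ of distortion less than $K$ is standard?
\end{question}

We also do not know whether our constant is optimal.

\begin{question}
What is the largest number that can replace $\sqrt2$ in Theorem \ref{thm:normalinvariant}?
\end{question}

\section{Technical Introduction}\label{sec:technical}

We first describe the local maps with which we work. Throughout, $V$ and $V'$ are $n$-dimensional Euclidean vector spaces, $B_r$ is the closed ball of radius $r$ about the origin, and $\pi_r:V\to B_r$ is the nearest point projection.

\begin{definition}\label{def:admissible}
Let $L\geq1$. A map $F:B_r\subset V\to V'$ is \emph{$L$-admissible} if $F(0)=0$ and there are numbers $0<\ell_F\leq L_F\leq L$ such that
\begin{equation}\label{eq:admissible}
\ell_F|y-z|\leq|F(y)-F(z)|\leq L_F|y-z|\ \text{ for all }y,z\in B_r,\qquad 2\ell_F^2-L_F^2\geq1.
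\end{equation}
We always extend $F$ to $V$ by $F\circ\pi_r$. The extension is $L_F$-Lipschitz.
\end{definition}

\begin{remark}\label{rmk:scaling}
The second condition in (\ref{eq:admissible}) implies $\ell_F\geq1$. It can be achieved by rescaling $V'$ exactly when $L_F/\ell_F<\sqrt2$. Also, if $F$ is $L$-admissible on $B_r$, then $v\mapsto\frac Rr F(\frac rR v)$ is $L$-admissible on $B_R$. We may therefore take the radius to be as large as we like.
\end{remark}

Now let $E$ and $E'$ be Euclidean vector bundles of rank $n$ over a closed manifold $X$, and let $B_r(E)$ be the disk bundle of radius $r$. Suppose that $F:B_r(E)\to E'$ is a continuous map over $X$ which is injective on each fiber and preserves the zero section. On each fiber $F$ has local degree $\pm1$, so it restricts to a fiber homotopy equivalence from the sphere bundle of $E$ to the complement of the zero section in $E'$. This defines a class $[F]\in[X,G/O]$; see Section \ref{subsec:GO}.

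\begin{theorem}\label{thm:bundles}
Let $F:B_r(E)\to E'$ be a continuous map over a closed manifold $X$. If there is $L\geq1$ such that $F_x:B_r(E_x)\to E'_x$ is $L$-admissible for every $x\in X$, then $[F]=0$ in $[X,G/O]$.
\end{theorem}

To prove this we would like to deform each $F_x$ to a linear isomorphism. As in \cite{Shikata66} and \cite{Karcher72} we do so by mollifying, but we let the mollifier depend on the map. Our mollifiers are the laws of the following random vectors.

\begin{definition}\label{def:mollifier}
Let $w=(w_1,\dots,w_k)\in V^k$ and $t=(t_1,\dots,t_k)\in[0,\infty)^k$. Let $Z$ be a standard Gaussian vector in $V$, and let $P_i$ be a Poisson variable with mean $t_i$, with $Z,P_1,\dots,P_k$ independent. Put
\begin{equation}\label{eq:Y}
Y:=Z+\sum_{i=1}^k(P_i-t_i)w_i,\qquad T:=\sum_{i=1}^kt_i|w_i|^2,
\end{equation}
so that $\E Y=0$ and $\E|Y|^2=n+T$. For a Lipschitz map $F:V\to V'$, the \emph{mollification of $F$ with jumps $w$ and intensities $t$} is
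\begin{equation}\label{eq:H}
H(v):=\E\big[F(v+Y)-F(Y)\big].
\end{equation}
\end{definition}

Mollification can contract some vectors a great deal. The main estimate says that, on average and up to a bounded error, it does not contract the jumps of the mollifier itself.

\begin{proposition}\label{prop:stretch}
For all $n,k\geq1$ and $b,R_0>0$ there is $\bar R=\bar R(n,k,b,R_0)\geq R_0$ with the following property. If $F$ is $L$-admissible on $B_R$ for some $R\geq\bar R$, and if $w\in(B_{R_0})^k$ and $t\in[0,b]^k$, then
\begin{equation}\label{eq:stretch}
\sum_{i=1}^kt_i|H(w_i)|^2\geq\sum_{i=1}^kt_i|w_i|^2-2nL^2.
\end{equation}
\end{proposition}

This is the only place where the constant $\sqrt2$ is used. It is essential that the error term in (\ref{eq:stretch}) does not depend on $k$ or $b$.

We apply the estimate with jumps that are very dense in a large ball. Given intensities $t$, we define new intensities by turning on precisely those jumps that $H$ contracts. At a fixed point of this rule all the active jumps are contracted, so (\ref{eq:stretch}) bounds $T$. If $b$ is large, it follows that no jump is contracted by much. Then $H$ vanishes only at the origin and has invertible derivative there, and $F$ can be deformed to $dH(0)$.

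The fixed point need not be unique, and there may be no way to choose it continuously in $x\in X$. The argument above therefore only shows that $[F]$ vanishes after pullback to a neighborhood of the set of all fixed points. This suffices because $G/O$ is an infinite loop space, so that Dold's fixed point transfer \cite{Dold76} applies.

\begin{remark}
The idea of proving that a class in an infinite loop space vanishes by first pulling it back along a map with a transfer goes back to the proof of the Adams conjecture by Becker -- Gottlieb \cite{BeckerGottlieb75}. The variance inequality behind Proposition \ref{prop:stretch} is a standard consequence of the chaos expansion (cf. \cite{HoudrePerezAbreu95}). We include proofs of the forms of both tools that we need.
\end{remark}

The remainder of the paper is organized as follows. Section \ref{sec:preliminaries} collects what we need about normal invariants, surgery, the transfer, and the maps $H$. In Section \ref{sec:stretch} we prove Proposition \ref{prop:stretch}, using the variance inequality of Appendix \ref{appendix:variance}. In Section \ref{sec:fixedpoint} we set up the fixed point problem for the intensities. In Section \ref{sec:vanishing} we prove Theorems \ref{thm:bundles}, \ref{thm:normalinvariant} and \ref{thm:main}.

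\section{Preliminaries}\label{sec:preliminaries}

\subsection{The space $G/O$ and normal invariants}\label{subsec:GO}
Our references for this subsection are \cite{MadsenMilgram79} and \cite{Wall99}. Two vector bundles $E$ and $E'$ of the same rank over $X$, together with a fiber homotopy equivalence $h$ between the complements of their zero sections, determine a class in $[X,G/O]$. We use the following properties of this class.
\begin{enumerate}
\item It is natural under pullback, and it depends only on the fiber homotopy class of $h$.
\item It is trivial if $h$ is the restriction of a vector bundle isomorphism.
\item Its image in $[X,BO]$ is, up to sign, the stable class of $E-E'$.
\end{enumerate}
By a theorem of Boardman -- Vogt \cite{BoardmanVogt68}, $G/O$ is an infinite loop space. In particular, for each $k$ it is homotopy equivalent to $\Omega^kB$ for some pointed space $B$.

Let $f:M\to N$ be a homeomorphism between closed Riemannian manifolds. For small $r>0$ define
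\begin{equation}\label{eq:Ffromf}
F:B_r(TM)\to f^*TN,\qquad F_x:=\exp_{f(x)}^{-1}\circ f\circ\exp_x.
\end{equation}

\begin{lemma}[cf. \cite{Milnor64}, {\cite[Essays IV and V]{KirbySiebenmann77}}, {\cite[Chapter 2]{MadsenMilgram79}}]\label{lemma:normalinvariant}
Up to a sign that depends on conventions, $f^*\nu(f)=[F]$ in $[M,G/O]$.
\end{lemma}

This is the standard fact that the normal invariant of a homeomorphism is the image of its smoothing invariant under $TOP/O\to G/O$. Indeed, $\nu(f)$ is the class of the stable fiber homotopy equivalence between the normal bundles of $M$ and $N$ that matches their Pontryagin--Thom collapse maps. For a homeomorphism, this equivalence is provided by the stable uniqueness of normal microbundles. It is therefore stably inverse to the isomorphism $f\times f$ of tangent microbundles, and (\ref{eq:Ffromf}) is $f\times f$ written in exponential coordinates.

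\subsection{Results from surgery theory}
We use the following consequences of the smooth surgery exact sequence.

\begin{theorem}[cf. \cite{Browder72}, {\cite[Chapters 4 and 10]{Wall99}}]\label{thm:surgery}
Let $f:M\to N$ be a simple homotopy equivalence between closed connected smooth manifolds of dimension $n\geq5$, and suppose that $\nu(f)$ is trivial. Then $f$ is normally bordant to the identity of $N$, and the following hold.
\begin{enumerate}
\item If the surgery obstruction group $L^s_{n+1}(\Z[\pi_1N],w_1(N))$ vanishes, then $f$ is homotopic to a diffeomorphism.
\item If $N$ is simply connected, then $N$ is diffeomorphic to $M\#\Sigma$ for some homotopy sphere $\Sigma$ that bounds a parallelizable manifold.
\item The map $f\times\id:M\times D^3\to N\times D^3$ is homotopic, as a map of pairs, to a diffeomorphism.
\end{enumerate}
\end{theorem}

The third statement is an instance of Wall's $\pi$--$\pi$ theorem, which applies because $N\times S^2\to N\times D^3$ induces an isomorphism of fundamental groups.

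\subsection{The fixed point transfer}

\begin{lemma}[cf. \cite{Dold76}]\label{lemma:transfer}
Let $X$ be a closed manifold, $Q\subset\R^k$ a compact cube, and $\Phi:X\times Q\to Q$ a continuous map. Let $U$ be a relatively open subset of $X\times Q$ that contains every $(x,t)$ with $\Phi(x,t)=t$, and let $p:U\to X$ be the projection. If $\alpha\in[X,G/O]$ satisfies $p^*\alpha=0$, then $\alpha=0$.
\end{lemma}

\begin{proof}
Let $q:\R^k\to Q$ be the nearest point projection, and define
\begin{equation*}
\Theta:X\times\R^k\to\R^k,\qquad\Theta(x,u):=u-\Phi(x,q(u)).
\end{equation*}
The difference $\Theta(x,u)-u$ is bounded, so $\Theta$ is proper. If $\Theta(x,u)=0$, then $u\in Q$ and $\Phi(x,u)=u$, so $(x,q(u))\in U$. Since $U$ is open, there is $\delta>0$ such that
\begin{equation}\label{eq:smalltheta}
|\Theta(x,u)|\leq\delta\quad\text{implies}\quad(x,q(u))\in U.
\end{equation}

Identify $G/O$ with $\Omega^kB$, the space of maps $(\R^k\cup\{\infty\},\infty)\to(B,*)$. Represent $\alpha$ by a map $a:X\to\Omega^kB$, and choose a homotopy $a_s:U\to\Omega^kB$, $s\in[0,1]$, from $a_0=a\circ p$ to the constant map $a_1=*$. We precompose all loops with a map of $\R^k\cup\{\infty\}$ that is homotopic to the identity and sends $\{|u|\geq\delta\}$ to $\infty$. After this, all the maps $a(x)$ and $a_s(x,t)$ take the value $*$ on $\{|u|\geq\delta\}$. Now put
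\begin{equation*}
c_s(x)(u):=\begin{cases}
a_s(x,q(u))\big(\Theta(x,u)\big)&\text{if }|\Theta(x,u)|\leq\delta,\\
*&\text{if }|\Theta(x,u)|\geq\delta.
\end{cases}
\end{equation*}
This is well defined by (\ref{eq:smalltheta}). It is continuous in $(s,x,u)$, and it equals $*$ for all $u$ outside a fixed ball. Hence $c_s:X\to\Omega^kB$ is a homotopy from $c_0$ to the constant map $c_1=*$. Finally, $c_0(x)(u)=a(x)(u-\Phi(x,q(u)))$ for all $u$, so the maps $u\mapsto a(x)(u-s\Phi(x,q(u)))$ form a homotopy from $a$ to $c_0$.
\end{proof}

\subsection{Elementary properties of the mollification}

\begin{lemma}\label{lemma:basic}
Let $F:V\to V'$ be $L$-Lipschitz with $F(0)=0$, and let $H$ be its mollification with jumps $w$ and intensities $t$. Then $H$ is $C^2$ and $L$-Lipschitz, $H(0)=0$, and for all $v\in V$,
\begin{align}
|H(v)-dH(0)v|&\leq\tfrac L2|v|^2,\label{eq:taylor}\\
|H(v)-F(v)|&\leq2L\sqrt{n+T}.\label{eq:close}
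\end{align}
Moreover, $H(v)$ and $dH(v)$ depend continuously on $(F,w,t,v)$, where $F$ ranges over the $L$-Lipschitz maps vanishing at $0$, with the topology of locally uniform convergence.
\end{lemma}

\begin{proof}
It is clear from (\ref{eq:H}) that $H$ is $L$-Lipschitz and vanishes at $0$. Conditioning on $P_1,\dots,P_k$ and differentiating the Gaussian convolution, we obtain
\begin{align}
dH(v)u&=\E\big[dF(v+Y)u\big]=\E\big[\langle Z,u\rangle F(v+Y)\big],\label{eq:dH}\\
d^2H(v)(u,u')&=\E\big[\langle Z,u'\rangle\,dF(v+Y)u\big].\notag
\end{align}
Thus $|d^2H(v)(u,u')|\leq L|u||u'|$, which gives (\ref{eq:taylor}). Next,
\begin{equation*}
|H(v)-F(v)|\leq\E|F(v+Y)-F(v)|+\E|F(Y)|\leq2L\,\E|Y|,
\end{equation*}
which gives (\ref{eq:close}).

For the last statement, write (\ref{eq:H}) and the last expression in (\ref{eq:dH}) as sums, over the values $m$ of $(P_1,\dots,P_k)$, of Gaussian integrals. For $t\in[0,b]^k$ the Poisson weights are at most $\prod_ib^{m_i}/m_i!$, and $|F(y)|\leq L|y|$. Continuity now follows from dominated convergence.
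\end{proof}

\section{The average stretch of the jumps under mollification}\label{sec:stretch}

In this section we prove Proposition \ref{prop:stretch}. For a random vector $W$ we write $\Var W:=\E|W-\E W|^2$. We first check that truncation at a large radius loses little variance.

\begin{lemma}\label{lemma:truncation}
There is $\bar R=\bar R(n,k,b,R_0)\geq R_0$ such that $\Var\pi_R(Y)\geq T$ whenever $R\geq\bar R$, $w\in(B_{R_0})^k$ and $t\in[0,b]^k$.
\end{lemma}

\begin{proof}
Since $|Y|\leq|Z|+R_0\sum_i(P_i+b)$, we have $\E|Y|^4\leq C$ for some $C=C(n,k,b,R_0)$. Using $\E Y=0$, we find
\begin{align*}
\E|Y|^2-\E|\pi_R(Y)|^2&\leq\E\big[|Y|^2\mathbf 1_{|Y|>R}\big]\leq CR^{-2},\\
|\E\,\pi_R(Y)|=|\E[\pi_R(Y)-Y]|&\leq\E\big[|Y|\mathbf 1_{|Y|>R}\big]\leq CR^{-3}.
\end{align*}
Hence $\Var\pi_R(Y)\geq n+T-CR^{-2}-C^2R^{-6}$, which is at least $T$ for large $R$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:stretch}]
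Let $\bar R$ be as in Lemma \ref{lemma:truncation}, and let $Y'$ be an independent copy of $Y$. Since $F=F\circ\pi_R$, the lower bound in (\ref{eq:admissible}) gives
\begin{equation}\label{eq:varlower}
2\Var F(Y)=\E|F(Y)-F(Y')|^2\geq\ell_F^2\,\E|\pi_R(Y)-\pi_R(Y')|^2=2\ell_F^2\Var\pi_R(Y)\geq2\ell_F^2T.
\end{equation}

For an upper bound we regard $F(Y)$ as a function of $(Z,P_1,\dots,P_k)$. Its derivative in $Z$ is $dF(Y)$. Increasing $P_i$ by one changes it by $F(Y+w_i)-F(Y)$, and the expectation of this change is $H(w_i)$. We apply Lemma \ref{lemma:variance} to each component of $F(Y)$ in an orthonormal basis of $V'$ and add the results. With $\|\cdot\|$ denoting the Hilbert--Schmidt norm, this gives
\begin{equation}\label{eq:varupper}
\begin{split}
2\Var F(Y)&\leq\E\|dF(Y)\|^2+\|\E\,dF(Y)\|^2\\
&\qquad+\sum_{i=1}^kt_i\,\E|F(Y+w_i)-F(Y)|^2+\sum_{i=1}^kt_i|H(w_i)|^2\\
&\leq2nL_F^2+L_F^2T+\sum_{i=1}^kt_i|H(w_i)|^2.
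\end{split}
\end{equation}
Combining (\ref{eq:varlower}) and (\ref{eq:varupper}) with (\ref{eq:admissible}), we conclude that
\begin{equation*}
\sum_{i=1}^kt_i|H(w_i)|^2\geq(2\ell_F^2-L_F^2)T-2nL_F^2\geq T-2nL^2.\qedhere
\end{equation*}
\end{proof}

\section{Choosing the mollifier via a fixed point problem}\label{sec:fixedpoint}

Given $n$ and $L\geq1$, we fix constants $R_0$, $\rho$, $\eta>0$ and $b$ such that
\begin{equation}\label{eq:constants}
R_0=5L^2\sqrt n,\qquad\rho=\frac1{10L},\qquad\sqrt\eta+(L+1)\eta\leq\frac\rho{10},\qquad b=\frac{3nL^2}\eta.
\end{equation}
Throughout this section, $w\in(B_{R_0})^k$ and $F$ is $L$-admissible on $B_R$, where $R\geq\bar R(n,k,b,R_0)$. For $t\in Q:=[0,b]^k$ we write $H_t$ for the mollification of $F$ with jumps $w$ and intensities $t$, and $T(t)=\sum_it_i|w_i|^2$.

Let $\psi(s):=\min\{1,\max\{0,s/\eta\}\}$, and define $\Phi:Q\to Q$ by
\begin{equation}\label{eq:Phi}
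\Phi(t)_i:=b\,\psi\Big(\tfrac12|w_i|^2-|H_t(w_i)|^2\Big),\qquad i=1,\dots,k.
\end{equation}

\begin{definition}\label{def:good}
We call $t\in Q$ \emph{good} for $(F,w)$ if
\begin{equation}\label{eq:good}
T(t)<5nL^2\qquad\text{and}\qquad|H_t(w_i)|^2>\tfrac12|w_i|^2-\eta\ \text{ for all }i.
\end{equation}
\end{definition}

\begin{lemma}\label{lemma:fixedgood}
Every fixed point of $\Phi$ is good.
\end{lemma}

\begin{proof}
Suppose that $\Phi(t)=t$. If $t_i>0$, then $|H_t(w_i)|^2<\frac12|w_i|^2$ by (\ref{eq:Phi}). Proposition \ref{prop:stretch} therefore gives
\begin{equation*}
T(t)-2nL^2\leq\sum_{i=1}^kt_i|H_t(w_i)|^2\leq\tfrac12T(t),
\end{equation*}
so $T(t)\leq4nL^2$. If the second condition in (\ref{eq:good}) failed for some $i$, then we would have $|w_i|^2\geq2\eta$ and $t_i=\Phi(t)_i=b$. This would imply $T(t)\geq2\eta b=6nL^2$, a contradiction.
\end{proof}

\begin{lemma}\label{lemma:goodhomotopy}
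Suppose that every point of $B_{R_0}$ is within distance $\eta$ of some $w_i$, and that $t$ is good. Then $dH_t(0)$ is invertible, and for all $v\in B_{R_0}$,
\begin{equation}\label{eq:nonvanishing}
|H_t(v)|\geq\tfrac12|v|\qquad\text{and}\qquad|H_t(v)-F(v)|<R_0.
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{eq:close}) and (\ref{eq:good}), $|H_t(v)-F(v)|\leq2L\sqrt{6nL^2}<R_0$.

Let $v\in B_{R_0}$, and choose $i$ with $|v-w_i|\leq\eta$. By (\ref{eq:good}) we have $|H_t(w_i)|\geq|w_i|/\sqrt2-\sqrt\eta$. Since $H_t$ is $L$-Lipschitz, (\ref{eq:constants}) gives
\begin{equation*}
|H_t(v)|\geq\frac{|v|}{\sqrt2}-\sqrt\eta-(L+1)\eta\geq\frac{|v|}{\sqrt2}-\frac\rho{10}.
\end{equation*}
Hence
\begin{equation}\label{eq:annulus}
|H_t(v)|\geq\tfrac35|v|\qquad\text{for }\rho\leq|v|\leq R_0.
\end{equation}
On the other hand, (\ref{eq:taylor}) gives
\begin{equation}\label{eq:ball}
|H_t(v)-dH_t(0)v|\leq\tfrac1{20}|v|\qquad\text{for }|v|\leq\rho.
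\end{equation}
Comparing (\ref{eq:annulus}) and (\ref{eq:ball}) on the sphere $|v|=\rho$, we find that $|dH_t(0)v|\geq\frac{11}{20}|v|$ on this sphere, and hence for all $v$ by linearity. So $dH_t(0)$ is invertible. A second application of (\ref{eq:ball}) shows that $|H_t(v)|\geq\frac12|v|$ for $|v|\leq\rho$.
\end{proof}

\section{Vanishing of the normal invariant}\label{sec:vanishing}

\subsection{Families of admissible maps}

\begin{proof}[Proof of Theorem \ref{thm:bundles}]
Let $R_0$, $\eta$ and $b$ be as in (\ref{eq:constants}). We first choose the jumps. Every point of $B_{R_0}(E)$ lies on a continuous section $\sigma$ of $B_{R_0}(E)$, and the points $v\in B_{R_0}(E_x)$ with $|v-\sigma(x)|<\eta$, for varying $x$, form an open subset of $B_{R_0}(E)$. By compactness there are finitely many continuous sections $w_1,\dots,w_k$ of $B_{R_0}(E)$ such that, for each $x$, every point of $B_{R_0}(E_x)$ is within distance $\eta$ of some $w_i(x)$.

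By Remark \ref{rmk:scaling} we may now assume that $r\geq\bar R(n,k,b,R_0)$, since rescaling does not change $[F]$. As $r\geq R_0$, the class $[F]$ is represented by the restriction of $F$ to the sphere bundle $S\subset E$ of radius $R_0$.

For $(x,t)\in X\times Q$, let $H_{x,t}:E_x\to E'_x$ be the mollification of $F_x$ with jumps $w(x)$ and intensities $t$. This definition uses only the inner product of $E_x$. Applying Lemma \ref{lemma:basic} in local orthonormal trivializations, we see that $H_{x,t}(v)$ and $dH_{x,t}(v)$ are continuous in $(x,t,v)$. Hence (\ref{eq:Phi}) defines a continuous map $\Phi:X\times Q\to Q$, and the set
\begin{equation*}
U:=\{(x,t)\in X\times Q:t\text{ is good for }(F_x,w(x))\}
\end{equation*}
is relatively open. By Lemma \ref{lemma:fixedgood}, $U$ contains every $(x,t)$ with $\Phi(x,t)=t$. By Lemma \ref{lemma:transfer}, it is enough to show that $p^*[F]=0$, where $p:U\to X$ is the projection.

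Let $(x,t)\in U$ and $v\in S_x$. We have $|F_x(v)|\geq|v|=R_0$, so by (\ref{eq:nonvanishing}),
\begin{equation*}
(1-s)F_x(v)+sH_{x,t}(v)\neq0\qquad\text{for all }s\in[0,1].
\end{equation*}
Next consider
\begin{equation*}
\int_0^1dH_{x,t}(\tau sv)v\,d\tau=\begin{cases}s^{-1}H_{x,t}(sv)&\text{if }0<s\leq1,\\ dH_{x,t}(0)v&\text{if }s=0.\end{cases}
\end{equation*}
The left-hand side is continuous in $(x,t,v,s)$, and the right-hand side is nonzero by Lemma \ref{lemma:goodhomotopy}. Together these two homotopies deform the pullback of $F|_S$, through maps over $U$ that avoid the zero section, to the restriction of the vector bundle isomorphism
\begin{equation*}
p^*E\to p^*E',\qquad(x,t,v)\mapsto(x,t,dH_{x,t}(0)v).
\end{equation*}
Therefore $p^*[F]=0$.
\end{proof}

\subsection{Homeomorphisms of small distortion}

\begin{proof}[Proof of Theorem \ref{thm:normalinvariant}]
Let $x_0\in M$. Choose $\ell\leq L<\sqrt2\,\ell$ such that (\ref{eq:distortion}) holds near $x_0$, and choose $\kappa>1$ such that $\kappa^4L<\sqrt2\,\ell$. The exponential maps of $M$ and $N$ are $\kappa$-bi-Lipschitz on all balls about the origin of sufficiently small radius. Hence there are $r>0$ and a neighborhood of $x_0$ such that, for $x$ in this neighborhood, the map $F_x$ of (\ref{eq:Ffromf}) satisfies
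\begin{equation*}
\kappa^{-2}\ell\,|y-z|\leq|F_x(y)-F_x(z)|\leq\kappa^2L\,|y-z|\qquad\text{for all }y,z\in B_r(T_xM).
\end{equation*}
Here $2(\kappa^{-2}\ell)^2-(\kappa^2L)^2>0$. Cover $M$ by finitely many such neighborhoods, and let $r$ be the least of the corresponding radii. After multiplying the inner product of $f^*TN$ by a large constant, all the maps $F_x$ are $L'$-admissible on $B_r$ for a single number $L'$.

Theorem \ref{thm:bundles} now gives $[F]=0$, so $\nu(f)$ is trivial by Lemma \ref{lemma:normalinvariant}. The image of $[F]$ in $[M,BO]$ is $\pm(TM-f^*TN)$, which proves the second statement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A homeomorphism is a simple homotopy equivalence by Chapman's theorem \cite{Chapman74}, and $\nu(f)$ is trivial by Theorem \ref{thm:normalinvariant}. So Theorem \ref{thm:surgery} applies. The odd-dimensional surgery obstruction groups vanish for the trivial group \cite{KervaireMilnor63} and for finite groups of odd order \cite{Bak75}, which gives (\ref{item:even}). Statement (\ref{item:odd}) is the second part of Theorem \ref{thm:surgery}, and (\ref{item:product}) follows from the third part by restricting to the boundary.

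To prove (\ref{item:psc}), suppose that $N$ admits a metric of positive scalar curvature. Let $W\to N\times[0,1]$ be a normal bordism from $f$ to the identity of $N$. Since $\dim W\geq6$, surgery below the middle dimension in the interior of $W$ makes this map $3$-connected \cite[Chapter 1]{Wall99}. As $f$ is a homotopy equivalence, the inclusion $M\to W$ then induces isomorphisms on $\pi_1$ and $\pi_2$, and the pair $(W,M)$ is $2$-connected. By \cite{Wall71}, $W$ is obtained from $M\times[0,1]$ by attaching handles of index at least $3$. Reading this decomposition backwards, we see that $M$ is obtained from $N$ by surgeries of codimension at least $3$. Such surgeries preserve the existence of a metric of positive scalar curvature (\cite{GromovLawson80}, \cite{SchoenYau79}). The converse follows by applying the same argument to $f^{-1}$.
\end{proof}

\appendix
\section{A variance inequality for Gaussian and Poisson variables}\label{appendix:variance}

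Let $Z=(Z_1,\dots,Z_n)$ and $P=(P_1,\dots,P_k)$ be as in Definition \ref{def:mollifier}, with $V=\R^n$. For a Lipschitz function $u(z,m)$ on $\R^n\times\Z_{\geq0}^k$, put
\begin{equation*}
\partial_ju:=\frac{\partial u}{\partial z_j}\quad(1\leq j\leq n),\qquad\partial_{n+i}u:=\sqrt{t_i}\,\big(u(z,m+e_i)-u(z,m)\big)\quad(1\leq i\leq k).
\end{equation*}
In the following statement all functions are evaluated at $(Z,P)$.

\begin{lemma}[cf. \cite{HoudrePerezAbreu95}]\label{lemma:variance}
For every Lipschitz function $u$,
\begin{equation*}
2\Var u\leq\sum_{j=1}^{n+k}\Big(\E|\partial_ju|^2+|\E\,\partial_ju|^2\Big).
\end{equation*}
\end{lemma}

\begin{proof}
We may discard the indices $i$ with $t_i=0$. Consider first a single variable $\xi$, which is either standard Gaussian or Poisson with mean $t>0$. For small $|s|$ put, respectively,
\begin{equation*}
e_s(\xi)=e^{s\xi-s^2/2}\qquad\text{or}\qquad e_s(\xi)=\Big(1+\frac s{\sqrt t}\Big)^{\xi}e^{-s\sqrt t},
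\end{equation*}
and expand $e_s=\sum_{a\geq0}s^aq_a/\sqrt{a!}$. Then $q_a$ is a polynomial of degree $a$, namely a normalized Hermite or Charlier polynomial, and $q_0=1$. In both cases $\E[e_se_{s'}]=e^{ss'}$, so the $q_a$ are orthonormal. They form a basis of $L^2$ because $\xi$ has exponential moments.

Multiplying the law of $\xi$ by $e_s$ produces the Gaussian law with mean $s$, or the Poisson law with mean $t+s\sqrt t$. Differentiating in $s$, we obtain $\frac d{ds}\E[ue_s]=\E[(\partial u)e_s]$ in both cases. Comparison of coefficients gives
\begin{equation}\label{eq:lowering}
\E[(\partial u)q_{a-1}]=\sqrt a\;\E[uq_a]\qquad\text{for }a\geq1.
\end{equation}

Returning to $n+k$ variables, the products $q_\alpha=\prod_jq_{\alpha_j}$, $\alpha\in\Z_{\geq0}^{n+k}$, form an orthonormal basis. Put $u_\alpha=\E[uq_\alpha]$ and $|\alpha|=\sum_j\alpha_j$. By (\ref{eq:lowering}) and Parseval's identity,
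\begin{equation*}
\Var u=\sum_{|\alpha|\geq1}u_\alpha^2,\qquad\sum_j\E|\partial_ju|^2=\sum_{|\alpha|\geq1}|\alpha|\,u_\alpha^2,\qquad\sum_j|\E\,\partial_ju|^2=\sum_{|\alpha|=1}u_\alpha^2.
\end{equation*}
In the sum of the last two expressions, each $u_\alpha^2$ with $|\alpha|\geq1$ has coefficient at least $2$.
\end{proof}

\end{document}
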